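\documentclass[11pt]{amsart}

\usepackage[a4paper,hmargin=3.2cm,vmargin=3.6cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs,enumerate,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\Hb{\mathbb{H}}
\newcommand\Sph{\mathbb{S}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\Bcal{\mathcal{B}}
\newcommand\Dcal{\mathcal{D}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\Vcal{\mathcal{V}}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
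\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\bf\LARGE Almost hyperbolic minimal submanifolds of flat tori}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.7cm}

\begin{quote}
{\small
\noindent {\bf Abstract}\hspace*{0.1cm}
We show that every closed hyperbolic $3$-manifold has finite coverings which immerse minimally into flat tori, with induced metrics arbitrarily close to the hyperbolic one. The same is true in higher dimensions for closed arithmetic hyperbolic manifolds whose first Betti number is virtually positive (see Theorem \ref{th:main}). Hence there are closed minimal submanifolds of flat tori, and complete periodic minimal submanifolds of Euclidean spaces, of any dimension $n\ge 3$ with all sectional curvatures close to $-1$ (see Corollary \ref{cor:main}). The proof rests on an analogue of Kazhdan's theorem on canonical metrics (see Theorem \ref{th:Kazhdan}) and on a perturbation theorem which needs no spectral gap (see Theorem \ref{th:correction}).

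\vspace*{0.1cm}
\noindent{\bf Keywords}\hspace*{0.1cm} minimal submanifolds, flat tori, hyperbolic manifolds, harmonic forms.

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 53C42; 53C43, 57K32, 22E40.}
\end{quote}

\section{Introduction}\label{sec:intro}

A classical theme of submanifold geometry is to find out which Riemannian metrics are induced by minimal immersions into spaces of constant curvature. When the ambient space is flat, the Gauss equation shows that the Ricci curvature is nonpositive. The natural compact objects in this case are the minimal submanifolds of flat tori, that is, the {\em periodic} minimal submanifolds of Euclidean spaces. Their general theory goes back to Nagano and Smyth \cite{NS}. Periodic minimal surfaces have been studied at length (see e.g.\ Meeks \cite{Meeks}), but much less is known in higher dimensions.

In this paper we ask whether a closed minimal submanifold of a flat torus, of dimension $n\ge3$, can have almost constant negative curvature, and which hyperbolic manifolds arise in this way up to finite coverings. We answer the first question in every dimension, and the second one for all $3$-manifolds and all arithmetic manifolds.

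\begin{theorem}\label{th:main}
Let $(M,g_0)$ be a closed connected hyperbolic manifold of dimension $n\ge 3$. Assume that either
\begin{enumerate}[\rm (i)]
\item $n=3$, or
\item $M$ is arithmetic and some finite covering of $M$ has positive first Betti number.
\end{enumerate}
Given $r\in\N$ and $\epsilon>0$, there are a finite covering $M'\to M$, a minimal immersion $u\colon M'\to\R^N/\Z^N$ for some $N$, and a constant $c>0$ such that
\[
	\|c\,u^*g_{\rm flat}-g_0\|_{\Cscr^r(M')}<\epsilon .
\]
\end{theorem}

The norm is taken with respect to the lift of $g_0$. The coordinate differentials of a minimal immersion into a flat torus are harmonic $1$-forms. Thus the condition on the Betti number in (ii) is necessary, and the passage to a covering cannot be avoided in general.

By Millson \cite{Millson}, manifolds satisfying (ii) exist in every dimension. This gives the following.

\begin{corollary}\label{cor:main}
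For every $n\ge3$ and $\epsilon>0$ there is a closed immersed minimal $n$-dimensional submanifold of a flat torus whose sectional curvatures lie in $(-1-\epsilon,-1+\epsilon)$. There is also a complete, properly immersed, minimal $n$-dimensional submanifold of a Euclidean space with the same curvature bounds.
\end{corollary}

Our second main result concerns harmonic forms of the hyperbolic metric itself. It supplies the approximate solutions for Theorem \ref{th:main}.

\begin{theorem}\label{th:Kazhdan}
Let $(M,g_0)$ be as in Theorem \ref{th:main}. There are finite coverings $M_j\to M$, harmonic maps $u_j\colon (M_j,g_0)\to\R^{N_j}/\Z^{N_j}$, and constants $c_j>0$ such that $\|c_j\,u_j^*g_{\rm flat}-g_0\|_{\Cscr^r(M_j)}\to0$ for every $r$.
\end{theorem}

We now compare these results with earlier work. For $n=2$ both theorems are classical. The Abel--Jacobi map of a Riemann surface is holomorphic, hence minimal, and by Kazhdan's theorem the induced metrics converge to a multiple of the hyperbolic metric along a tower of regular coverings exhausting the disc (see \cite[Appendix]{McMullen}). Neither step extends to $n\ge3$. The first one uses the complex structure. The second one uses square integrable harmonic $1$-forms on the universal covering, and $\Hb^n$ has none for $n\ge 3$.

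The known periodic examples of higher dimension include products, complex submanifolds of complex tori, and the Schwarz type hypersurfaces of Choe and Hoppe \cite{CH}. To our knowledge, no example of dimension $n\ge3$ with almost constant negative curvature was known, and no negatively curved example of odd dimension. Exactly constant negative curvature is impossible for $n=2$ (see Bryant \cite{Bryant}), and Di Scala \cite{DS} conjectured that an Einstein or locally homogeneous minimal submanifold of a Euclidean space is totally geodesic. Corollary \ref{cor:main} shows that this conjecture has no pinched version that is uniform in the codimension.

Our question is the flat counterpart of Yau's problem on negatively curved closed minimal surfaces in round spheres \cite[Problem 101]{Yau}; we have not found it stated in print for tori. In spheres, Song \cite{Song} constructed minimal surfaces which are almost hyperbolic in an averaged sense. Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT} obtained everywhere negative curvature, and Caniato \cite{Caniato} recently did so in $\Sph^4$. The expectation that there are analogues of dimension $n\ge3$ in spheres is discussed in \cite{GKMP}; we do not treat spheres here. From \cite{Song,ALRT} we take the idea of approximating a homogeneous minimal submanifold of infinite codimension by means of finite dimensional representations. Those papers use strong convergence of representations and minimization. We use harmonic cocycles and the implicit function theorem.

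Our construction gives immersions, and we obtain no bound on $N$. We leave the following open.

\begin{problem}
Can the immersions in Theorem \ref{th:main} be chosen to be embeddings? Does the theorem hold for nonarithmetic manifolds of dimension $n\ge4$?
\end{problem}

The proof has three parts. The Busemann functions define an equivariant isometric minimal immersion of $\Hb^n$ into a Hilbert space $\Hcal$ of functions on the sphere at infinity. We first show that it is nondegenerate and cohomologically rigid on every compact quotient. Nondegeneracy comes from an invariant $n$-form on $\Hcal$, which for $n=3$ is the volume functional studied by Wente \cite{Wente}. We use this form as a calibration to second order, in the spirit of Besson, Courtois and Gallot \cite{BCG}. Next we show that any finite dimensional equivariant harmonic map which is close to this model can be corrected to a minimal immersion. Cohomological rigidity takes the place of a spectral gap at this point, so we need no control of the small eigenvalues of the coverings. Finally we construct such harmonic maps with integral periods. In case (ii) they come from Hecke correspondences. In case (i) they come from the nearly geodesic surfaces of Kahn and Markovi\'c \cite{KM}, in the equidistributed form due to Labourie \cite{Labourie} and Al Assal \cite{AlAssal}, and from Agol's separability theorem \cite{Agol}.

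The notation is fixed in Section \ref{sec:prelim}. The three parts of the proof occupy Sections \ref{sec:model}, \ref{sec:correction} and \ref{sec:coverings}, and they are put together in Section \ref{sec:proof}.

\section{Notation and preliminaries}\label{sec:prelim}

Let $n\ge3$. We denote by $(\Hb^n,g_0)$ the hyperbolic space, by $G$ its group of orientation preserving isometries, and by $K=SO(n)$ the stabilizer of a base point $o$. Passing to a double covering if necessary, we assume that $M=\Gamma\backslash\Hb^n$ with $\Gamma\subset G$. Unless another metric is indicated, the operators $\nabla$, $\dv$, $\tr$ and all integrals refer to $g_0$. We identify $2$-tensors with endomorphisms and write $\sym$ for the symmetric part.

Let $\rho$ be an orthogonal representation of $\Gamma$ on a separable real Hilbert space $E$. An {\em $E$-valued form on $M$} is an $E$-valued form $\alpha$ on $\Hb^n$ such that $\gamma^*\alpha=\rho(\gamma)\alpha$ for all $\gamma\in\Gamma$. It is {\em harmonic} if $d\alpha=d^*\alpha=0$. We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s$ over $M$. For $1$-forms we have
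\begin{equation}\label{eq:elliptic}
	\|\alpha\|_{s+1}\le C_s\big(\|d\alpha\|_s+\|d^*\alpha\|_s+\|\alpha\|_0\big).
\end{equation}
The constant is {\em independent of $(E,\rho)$}. To see this, apply the local scalar estimates to the coordinates in an orthonormal basis of $E$ and add the squares. The same remark applies to the Sobolev embedding and multiplication theorems.

Let $\Bcal(E)$ be the $L^2$-closure of the space of forms $dv$, where $v$ is a smooth $E$-valued $0$-form on $M$. Let $P$ be the orthogonal projection onto $\Bcal(E)$. Since $dP\alpha=0$ and $d^*P\alpha=d^*\alpha$, the estimate \eqref{eq:elliptic} bounds $P$ on each $H^s$ independently of $(E,\rho)$. If $\alpha$ is closed, then $\alpha-P\alpha$ is harmonic. If $\dim E<\infty$, then all forms in $\Bcal(E)$ are exact.

Given $E$-valued $1$-forms $\alpha,\beta$ and a symmetric $2$-tensor $\sigma$, we set
\[
	(\beta\cdot\alpha)(X,Y)=\la\beta(X),\alpha(Y)\ra,\qquad (\sigma\alpha)(X)=\alpha(\sigma X).
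\]
Thus $\alpha\cdot\alpha$ is the tensor induced by a primitive $\Hb^n\to E$ of a closed form $\alpha$. If $\alpha$ is harmonic for a metric $g$ and $\alpha\cdot\alpha=g$, then this primitive is an isometric minimal immersion.

\begin{definition}\label{def:Gram}
The {\em Gram kernel} of an $E$-valued $1$-form $\alpha$ is
\[
	\Kcal_\alpha(X,Y)=\la\alpha_p(X),\alpha_q(Y)\ra,\qquad X\in T_p\Hb^n,\ \ Y\in T_q\Hb^n .
\]
\end{definition}

By \eqref{eq:elliptic}, the Gram kernels of harmonic forms with bounded $L^2$-norms are precompact in $\Cscr^\infty_{\rm loc}(\Hb^n\times\Hb^n)$, even if the representation varies. Convergence of kernels will always be meant in this topology.

\begin{definition}\label{def:induced}
Let $\Gamma_1\subset\Gamma$ be a subgroup of finite index, let $\omega$ be a harmonic $1$-form with integral periods on $\Gamma_1\backslash\Hb^n$, and let $c>0$. We call
\[
	\alpha=c\,(\gamma^*\omega)_{\gamma\in\Gamma_1\backslash\Gamma}
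\]
an {\em induced form}. It is a harmonic form on $M$ with values in the permutation representation $\R^{\Gamma_1\backslash\Gamma}$, and $\|\alpha\|_0=c\|\omega\|_{L^2(\Gamma_1\backslash\Hb^n)}$.
\end{definition}

Let $Z^s$ be the space of divergence free symmetric $2$-tensors of class $H^s$ on $M$. By Berger and Ebin \cite{BE}, every symmetric $2$-tensor of class $H^s$ is the $L^2$-orthogonal sum of an element of $Z^s$ and a tensor $\sym\nabla Y$, where $Y$ is a vector field of class $H^{s+1}$. The projection $\Pi$ onto $Z^s$ is a pseudodifferential operator of order $0$. Its principal symbol at $\xi$ is the orthogonal projection onto $\{\sigma\colon\sigma\xi=0\}$.

The Bianchi operator of a metric $g$ is $\mathrm B_gh=\dv_gh-\frac12d\tr_gh$. Since $g_0$ is hyperbolic,
\begin{equation}\label{eq:Bianchi}
	\mathrm B_{g_0}(2\sym\nabla Y)=-\nabla^*\nabla Y-(n-1)Y .
\end{equation}
The operator on the right is an isomorphism $H^2\to L^2$.

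\section{A minimal immersion of $\Hb^n$ into a Hilbert space}\label{sec:model}

Let $\Sph$ be the sphere at infinity of $\Hb^n$. For $p\in\Hb^n$, let $\theta=\theta_p\colon\Sph\to T_p\Hb^n$ be the identification with the unit sphere given by geodesic rays, and let $d\theta$ be the round probability measure. Expand $f\in\Cscr^\infty(\Sph)$ into spherical harmonics $f_\ell$ of degree $\ell$ with respect to $p$, and set
\begin{equation}\label{eq:norm}
	|f|^2=n\sum_{\ell\ge1}\mu_\ell\int_\Sph f_\ell^2\,d\theta,\qquad
	\mu_\ell=\frac{\ell(\ell+1)\cdots(\ell+n-2)}{(n-1)!}.
\end{equation}
This is the conformally invariant Sobolev seminorm of order $(n-1)/2$ (see Beckner \cite{Beckner}), so it does not depend on $p$. Let $\Hcal$ be the completion of $\Cscr^\infty(\Sph)/\R$. Then $\pi(g)f=f\circ g^{-1}$ is an orthogonal representation of $G$ on $\Hcal$.

Define an $\Hcal$-valued $1$-form on $\Hb^n$ by
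\[
	\tau_p(X)=\la X,\theta_p\ra .
\]
Clearly $g^*\tau=\pi(g)\tau$ for $g\in G$, and $\tau\cdot\tau=g_0$ by \eqref{eq:norm}. The Busemann function $b$ of a point $\xi\in\Sph$ has gradient $-\theta_p(\xi)$ and Hessian $g_0-db\otimes db$. Since constants vanish in $\Hcal$, it follows that
\begin{equation}\label{eq:Hess}
	\nabla\tau(X,Y)=\la X,\theta\ra\la Y,\theta\ra .
\end{equation}
This tensor is symmetric and trace free, so $\tau$ is harmonic. Its values at $p$ have degree $2$, hence they are orthogonal to those of $\tau_p$. Along a unit speed geodesic with velocity $X$, the function $y=\la X,\theta\ra$ satisfies $y'=y^2-1$. Repeated differentiation shows that the closed span of the values of $\tau$ contains all polynomials in $\theta_o$. Therefore, {\em the values of $\tau$ span a dense subspace of $\Hcal$.}

We regard $\tau$ as an $\Hcal$-valued form on $M$. The quadratic form $Q$ below is the second variation of the volume of its primitive.

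\begin{theorem}\label{th:model}
\begin{enumerate}[\rm (a)]
\item Every harmonic $\Hcal$-valued $1$-form on $M$ is a constant multiple of $\tau$.
\item Let $\beta\in\Bcal(\Hcal)$ be of class $\Cscr^2$ and set $B=\beta\cdot\tau$. Then
\[
	Q(\beta):=\int_M|\beta|^2+(\tr B)^2-2|\sym B|^2\ \ge\ 0 .
\]
If $Q(\beta)=0$, then $\beta=d(\tau(Y))$ for a vector field $Y$ of class $\Cscr^2$ on $M$.
\end{enumerate}
\end{theorem}

Part (a) depends on a decay estimate. Let $e_1,\ldots,e_n$ be an orthonormal basis of $T_o\Hb^n=\R^n$, let $a_t\in G$ be the transvection of length $t$ in the direction $e_1$, and write $|g|=\mathrm{dist}(o,go)$. Let $\Vcal$ be the space of $L^2$ maps $F\colon\Gamma\backslash G\to\Hcal$ with mean zero. It carries the orthogonal representation
\[
	(U(h)F)(g)=\pi(h)F(gh).
\]
Let $\Dcal\subset\Vcal$ be the dense subspace spanned by the products $f\otimes v$, where $f$ is a smooth $K$-finite function with mean zero and $v$ is a polynomial in $\theta_o$. The operator $P_1=n\int_K\tr(k)U(k)\,dk$ is the orthogonal projection onto the $K$-isotypic component of type $\R^n$, and it preserves $\Dcal$.

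\begin{lemma}\label{lem:decay}
If $b\in P_1\Vcal$ and $w\in\Dcal$, then $e^t\la U(a_t)b,w\ra\to0$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $v,v'$ be polynomials. By \eqref{eq:norm} we have $\la\pi(g)v,v'\ra=\int(v\circ g^{-1})\,v''d\theta$, where $v''$ is a polynomial with mean zero. There are points $\xi_\pm\in\Sph$, depending on $g$, such that
\[
	\mathrm{dist}(g^{-1}\xi,\xi_-)\le Ce^{-|g|}/\mathrm{dist}(\xi,\xi_+),\qquad \xi\in\Sph.
\]
Subtracting the constant $v(\xi_-)$ from $v\circ g^{-1}$ and using $\dim\Sph\ge2$, we get $|\la\pi(g)v,v'\ra|\le Ce^{-|g|}$.

The action of $G$ on $\Gamma\backslash G$ is exponentially mixing: there is $\delta>0$ such that the matrix coefficients of smooth functions with mean zero are $O(e^{-\delta|g|})$ (see \cite[Section 2.4]{KlM}). Hence
\begin{equation}\label{eq:decay}
	|\la U(g)w,w'\ra|\le C_{w,w'}\,e^{-(1+\delta)|g|},\qquad w,w'\in\Dcal .
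\end{equation}

Set $w_t=e^tP_1U(a_{-t})w$ for $t\ge1$. If $\vartheta$ is the angle between $e_1$ and $ke_1$, then $\cosh|a_tka_{-t}|=1+2\sinh^2t\,\sin^2(\vartheta/2)$. As $n\ge3$, the estimate \eqref{eq:decay} gives
\[
	\|w_t\|^2\le Ce^{2t}\int_K|\la U(a_tka_{-t})w,w\ra|\,dk
	\le C'e^{2t}\int_0^\pi\frac{\vartheta\,d\vartheta}{(1+e^{2t}\vartheta^2)^{1+\delta}}\le C''.
\]
For $w'\in\Dcal$ it also gives $\la w_t,w'\ra=e^t\la U(a_{-t})w,P_1w'\ra\to0$. Thus $w_t\to0$ weakly, and $e^t\la U(a_t)b,w\ra=\la b,w_t\ra\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:model} {\rm (a)}]
We first derive a mean value formula. Let $y$ be a harmonic function on $\Hb^n$ and let $X\in\R^n$. Separation of variables shows that
\[
	\int y(\exp_ot\theta)\la X,\theta\ra\,d\theta=\tfrac1n\,\lambda(t)\,dy_o(X),
\]
where $\lambda$ solves $(\sinh^{n-1}t\,\lambda')'=(n-1)\sinh^{n-3}t\,\lambda$ with $\lambda(0)=0$ and $\lambda'(0)=1$. In particular, $\lambda$ is increasing. The function $\la X,\theta\ra$ is an eigenfunction on the unit sphere with eigenvalue $n-1$ and gradient $X-\la X,\theta\ra\theta$. Integration by parts therefore yields
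\begin{equation}\label{eq:mean}
	dy_o(X)=c(t)\sum_{i=2}^n\int_K\la X,ke_i\ra\,dy\big((ka_t)_*e_i\big)\,dk,
	\qquad c(t)=\frac{n\sinh t}{(n-1)\lambda(t)} .
\end{equation}
Note that $c(t)=O(e^t)$ as $t\to+\infty$.

Now let $\beta$ be a harmonic $\Hcal$-valued form on $M$. For $X\in\R^n$ define $b_X\colon\Gamma\backslash G\to\Hcal$ by $b_X(g)=\pi(g)^{-1}\beta(g_*X)$. Then $U(k)b_X=b_{kX}$ for $k\in K$, so the mean value of $b_X$ is a $K$-equivariant linear function of $X$. By Schur's lemma it is a multiple of $\tau_o(X)$. For $\beta=\tau$ we have $b_X\equiv\tau_o(X)$. After subtracting a multiple of $\tau$ from $\beta$, we may thus assume that $b_X\in P_1\Vcal$ for all $X$.

Applying \eqref{eq:mean} to the coordinates of $\pi(g)^{-1}g^*\beta$ gives
\[
	b_X=c(t)\sum_{i=2}^n\int_K\la X,ke_i\ra\,U(ka_t)b_{e_i}\,dk .
\]
For $w\in\Dcal$ it follows that $\la b_X,w\ra=c(t)\sum_{i\ge2}\la U(a_t)b_{e_i},w_i\ra$, where
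\[
	w_i=\int_K\la X,ke_i\ra\,U(k)^{-1}w\,dk\in\Dcal .
\]
Letting $t\to+\infty$ and using Lemma \ref{lem:decay}, we get $\la b_X,w\ra=0$. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:model} {\rm (b)}]
Consider the $G$-invariant alternating $n$-linear form
\[
	\phi(f_1,\ldots,f_n)=\int_\Sph f_1\,df_2\wedge\cdots\wedge df_n
\]
on $\Cscr^\infty(\Sph)/\R$. Since $n\ge3$, we have $\Hcal\subset H^1(\Sph)/\R$, so $\phi$ extends continuously to $f_1,f_2\in\Hcal$ when the other arguments are smooth. If $v$ is a smooth $\Hcal$-valued $0$-form on $M$, then $\phi(v,dv,\tau,\ldots,\tau)$ is an ordinary $(n-1)$-form on $M$. Its differential is $\phi(dv,dv,\tau,\ldots,\tau)$.

Fix an oriented orthonormal basis $e_1,\ldots,e_n$ at a point $p$, and let $\theta_1,\ldots,\theta_n$ be the coordinates of $\theta_p$. Set $L_{ij}=\theta_i\partial_j-\theta_j\partial_i$. On $\Sph$, the form $df\wedge d\theta_3\wedge\cdots\wedge d\theta_n$ equals $L_{12}f$ times the volume form. Hence $\phi(\beta,\beta,\tau,\ldots,\tau)(e_1,\ldots,e_n)$ is a fixed nonzero multiple of
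\[
	\Ncal(\beta)=n\sum_{i,j}\int_\Sph\beta(e_i)\,L_{ij}\beta(e_j)\,d\theta .
\]
Stokes' theorem and continuity in $L^2$ now give
\begin{equation}\label{eq:null}
	\int_M\Ncal(\beta)=0\quad\text{for all }\beta\in\Bcal(\Hcal).
\end{equation}

Write $\beta=\sum_{\ell\ge1}\beta_\ell$, where the values of $\beta_\ell$ at $p$ have degree $\ell$ with respect to $p$. The operators $L_{ij}$ preserve degrees, so $\Ncal(\beta)=\sum_\ell\Ncal(\beta_\ell)$. Since $\beta_1(e_i)=\sum_jB_{ij}\theta_j$, we have $|\beta_1|^2=|B|^2$ and $\Ncal(\beta_1)=(\tr B)^2-\tr(B^2)$. Using $2|\sym B|^2=|B|^2+\tr(B^2)$ and \eqref{eq:null}, we obtain
\begin{equation}\label{eq:Q}
	Q(\beta)=\int_M\Big(\Ncal(\beta_1)+\sum_{\ell\ge2}|\beta_\ell|^2\Big)
	=\int_M\sum_{\ell\ge2}\big(|\beta_\ell|^2-\Ncal(\beta_\ell)\big).
\end{equation}

Represent $\beta_\ell$ at $p$ by a vector $b=(b_1,\ldots,b_n)$ of homogeneous harmonic polynomials of degree $\ell$ on $\R^n$. By \eqref{eq:norm} we have $\Ncal(\beta_\ell)=\mu_\ell^{-1}\la b,\Lcal b\ra$, where $\Lcal$ is the symmetric operator
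\[
	(\Lcal b)_i=\sum_jL_{ij}b_j=\theta_i\dv b-\partial_i\la\theta,b\ra+b_i .
\]
Here the differential operators are Euclidean, and $\Delta\la\theta,b\ra=2\dv b$. Direct substitution gives three families of eigenvectors.
\begin{enumerate}[\rm (1)]
\item If $b=\nabla F$ with $F$ harmonic of degree $\ell+1$, then $\Lcal b=-\ell b$.
\item If $\la\theta,b\ra=0$, then $\Lcal b=b$.
\item If $b=|\theta|^2\nabla F-(2\ell+n-4)F\theta$ with $F$ harmonic of degree $\ell-1$, then $\la\theta,b\ra=-(\ell+n-3)|\theta|^2F$ and $\Lcal b=(\ell+n-2)b$.
\end{enumerate}
These families span, because the biharmonic polynomial $\la\theta,b\ra$ is always of the form $F_{\ell+1}+|\theta|^2F_{\ell-1}$ with $F_{\ell\pm1}$ harmonic.

The ratio $(\ell+n-2)/\mu_\ell$ equals $1$ for $\ell=2$ and is at most $2/n<1$ for $\ell\ge3$. So every term on the right of \eqref{eq:Q} is nonnegative. If $Q(\beta)=0$, then $\beta_\ell=0$ for $\ell\ge3$ and $\beta_2$ is of type (3). In view of \eqref{eq:Hess}, this means that $\beta_2=\nabla\tau(\cdot,Y)$ for a vector field $Y$ of class $\Cscr^2$. Thus
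\[
	\eta:=\beta-d(\tau(Y))=\tau\circ A
\]
for some endomorphism field $A$ of class $\Cscr^1$.

The degree $2$ part of the equation $d\eta=0$ says that $\la X,\theta\ra\la AZ,\theta\ra-\la Z,\theta\ra\la AX,\theta\ra$ is constant on $\Sph$ for all $X,Z$. It vanishes at a unit vector orthogonal to $X$ and $Z$, so it is the zero polynomial. Taking $X$ and $Z$ independent, we see that $AZ$ is a multiple of $Z$ for every $Z$. Hence $\eta=a\tau$ for a function $a$, and $da\wedge\tau=0$ shows that $a$ is constant. Finally, $\eta\in\Bcal(\Hcal)$ is orthogonal to the harmonic form $\tau$, so $a=0$.
\end{proof}

\section{Correcting harmonic maps to minimal immersions}\label{sec:correction}

The next result holds for every closed oriented hyperbolic manifold of dimension $n\ge3$. It makes no assumption on the spectra of the twisted Laplacians.

\begin{theorem}\label{th:correction}
Let $\alpha_j$ be harmonic $1$-forms on $M$ with values in finite dimensional orthogonal representations $E_j$ of $\Gamma$, and assume that $\Kcal_{\alpha_j}\to\Kcal_\tau$. Let $r\in\N$. For all large $j$ there are a smooth metric $g_j$ on $M$ and a smooth $E_j$-valued form $\tilde\alpha_j$, cohomologous to $\alpha_j$, such that $\tilde\alpha_j$ is harmonic for $g_j$, $\tilde\alpha_j\cdot\tilde\alpha_j=g_j$, and $g_j\to g_0$ in $\Cscr^r(M)$.
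\end{theorem}

\begin{proof}
Fix an integer $s>n/2+\max\{r,3\}$. The forms $\alpha_j$ are bounded in every Sobolev norm. Let $P_j$ be the projection onto $\Bcal(E_j)$.

We use the harmonic map gauge, which is familiar from the theory of Einstein metrics. For small $\sigma\in Z^s$ consider the metric
\[
	g_\sigma=\det(I+\sigma)^{1/(n-2)}\,(I+\sigma)^{-1}.
\]
It satisfies $g_\sigma^{-1}\sqrt{\det g_\sigma}=I+\sigma$. Hence a closed form $\alpha$ is harmonic for $g_\sigma$ precisely when $d^*((I+\sigma)\alpha)=0$. The condition $\dv\sigma=0$ says that the identity map $(M,g_\sigma)\to(M,g_0)$ is harmonic. The derivative of $\sigma\mapsto g_\sigma$ at $0$ is $\sigma\mapsto-h(\sigma)$, where
\begin{equation}\label{eq:h}
	h=h(\sigma)=\sigma-\frac{\tr\sigma}{n-2}\,g_0,\qquad \sigma=h-\tfrac12(\tr h)g_0 .
\end{equation}

Define $\alpha_j(\sigma)$ by the equation $\alpha_j(\sigma)=\alpha_j-P_j(\sigma\alpha_j(\sigma))$. It is given by a Neumann series which converges in $H^s$, uniformly in $j$, for $\sigma$ in a small ball $\Omega\subset Z^s$ around $0$. The form $\alpha_j(\sigma)$ is cohomologous to $\alpha_j$. It is harmonic for $g_\sigma$, since $P_j((I+\sigma)\alpha_j(\sigma))=0$. Set
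\[
	F_j\colon\Omega\to Z^s,\qquad F_j(\sigma)=\Pi\big(\alpha_j(\sigma)\cdot\alpha_j(\sigma)-g_\sigma\big).
\]
These maps are smooth, and their second derivatives are bounded uniformly in $j$. By the assumption, $F_j(0)\to0$. Furthermore, $dF_j(0)=L-T_j$, where
\[
	L\sigma=\Pi h(\sigma),\qquad T_j\sigma=2\Pi\sym\big(P_j(\sigma\alpha_j)\cdot\alpha_j\big).
\]

\begin{lemma}\label{lem:inverse}
For all large $j$ the operators $L-T_j\colon Z^s\to Z^s$ are invertible, with uniformly bounded inverses.
\end{lemma}

\begin{proof}
Extend $L$ by the identity on $\ker\Pi$. We obtain the selfadjoint pseudodifferential operator $\sigma\mapsto\sigma-(n-2)^{-1}\Pi(\tr(\Pi\sigma)g_0)$ of order $0$. Its principal symbol has the eigenvalues $1$ and $1-\frac{n-1}{n-2}\ne0$. Hence $L$ is Fredholm of index $0$ on $Z^s$, and
\begin{equation}\label{eq:L}
	\|\sigma\|_s\le C(\|L\sigma\|_s+\|\sigma\|_0).
\end{equation}
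For $\sigma\in Z^s$ we have $d^*(\sigma\alpha_j)=-\la\sigma,\nabla\alpha_j\ra$, so \eqref{eq:elliptic} gives
\begin{equation}\label{eq:gain}
	\|P_j(\sigma\alpha_j)\|_{s+1}+\|T_j\sigma\|_{s+1}\le C\|\sigma\|_s
\end{equation}
uniformly in $j$. Thus $L-T_j$ has index $0$ as well.

If the lemma fails, then along a subsequence there are $\sigma_j\in Z^s$ with $\|\sigma_j\|_s=1$ and $\|(L-T_j)\sigma_j\|_s\to0$. By \eqref{eq:L}, \eqref{eq:gain} and Rellich's theorem, we may assume that $\sigma_j\to\sigma\ne0$ in $Z^s$. The forms $\beta_j=P_j(\sigma_j\alpha_j)$ are bounded in $\Cscr^2$. So we may also assume that the functions $\la(\beta_j)_p(X),(\alpha_j)_q(Y)\ra$ converge in $\Cscr^1_{\rm loc}$ in both variables.

We construct an $\Hcal$-valued limit of $\beta_j$. To a finite sum $v=\sum_l\tau_{q_l}(Y_l)\in\Hcal$ associate the vectors $v_j=\sum_l(\alpha_j)_{q_l}(Y_l)\in E_j$. Convergence of the Gram kernels implies that $|v_j|\to|v|$ and $\la\alpha_j,v_j\ra\to\la\tau,v\ra$. Since such vectors $v$ are dense in $\Hcal$, the formula
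\[
	\la\beta(X),v\ra=\lim_{j\to\infty}\la\beta_j(X),v_j\ra
\]
defines a bounded, weakly continuous, $\Gamma$-equivariant $\Hcal$-valued $1$-form $\beta$. Moreover, $\beta_j\cdot\alpha_j\to\beta\cdot\tau$ uniformly on $M$. Passing to the limit in the corresponding identities for $\beta_j$, we get
\begin{equation}\label{eq:limit}
	d\beta=0,\qquad d^*(\beta-\sigma\tau)=0,\qquad\int_M\la\beta,\tau\ra=0 .
\end{equation}
By elliptic regularity, $\beta\in H^{s+1}$. The harmonic part of $\beta$ is a multiple of $\tau$ by Theorem \ref{th:model} (a), so it vanishes by the last identity. Hence $\beta\in\Bcal(\Hcal)$.

From $(L-T_j)\sigma_j\to0$ we infer that $h(\sigma)-2\sym(\beta\cdot\tau)=2\sym\nabla Y$ for a vector field $Y\in H^{s+1}$. Set
\[
	\beta'=\beta+d(\tau(Y))\in\Bcal(\Hcal),\qquad B=\beta'\cdot\tau=\beta\cdot\tau+\nabla Y .
\]
Then $h(\sigma)=2\sym B$, and $\sigma=2\sym B-(\tr B)g_0$ by \eqref{eq:h}. Since $\nabla\beta'$ is symmetric and $\nabla\tau$ is symmetric and trace free, taking the divergence of the last formula gives
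\[
	0=(\dv\sigma)(X)=\la\dv\beta',\tau(X)\ra\quad\text{for all }X.
\]
Therefore $\int_M\la d(\tau(Y)),\beta'\ra=0$. Together with the second identity in \eqref{eq:limit}, this yields
\[
	\int_M|\beta'|^2=\int_M\la\beta,\beta'\ra=\int_M\la\sigma\tau,\beta'\ra
	=\int_M\la\sigma,B\ra=\int_M2|\sym B|^2-(\tr B)^2 .
\]
In other words, $Q(\beta')=0$. By Theorem \ref{th:model} (b) we have $\beta'=d(\tau(Y'))$ for some $Y'$, so $h(\sigma)=2\sym\nabla Y'$. Now $\mathrm B_{g_0}h(\sigma)=\dv\sigma=0$, and \eqref{eq:Bianchi} forces $Y'=0$. Thus $\sigma=0$, a contradiction.
\end{proof}

By Lemma \ref{lem:inverse} and the contraction principle, for all large $j$ there is $\sigma_j\in\Omega$ with $F_j(\sigma_j)=0$ and $\|\sigma_j\|_s\le C\|F_j(0)\|_s\to0$. Set $g_j=g_{\sigma_j}$ and $\tilde\alpha_j=\alpha_j(\sigma_j)$. The equation $F_j(\sigma_j)=0$ means that
\[
	D_j:=\tilde\alpha_j\cdot\tilde\alpha_j-g_j=\sym\nabla Y_j
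\]
for a vector field $Y_j$. As $\tilde\alpha_j$ is harmonic for $g_j$, its stress-energy tensor is divergence free, that is, $\mathrm B_{g_j}(\tilde\alpha_j\cdot\tilde\alpha_j)=0$. Hence $\mathrm B_{g_j}D_j=0$, and \eqref{eq:Bianchi} gives
\[
	\|Y_j\|_2\le C\|(\mathrm B_{g_0}-\mathrm B_{g_j})D_j\|_0\le C'\|\sigma_j\|_s\|Y_j\|_2 .
\]
For large $j$ it follows that $Y_j=0$, so $\tilde\alpha_j\cdot\tilde\alpha_j=g_j$.

It remains to check smoothness. A primitive $x$ of $\tilde\alpha_j$ is a minimal immersion of class $\Cscr^3$, so it maps small open sets onto real analytic submanifolds of $E_j$. The local inverses of $x$ are harmonic maps from these submanifolds to $(\Hb^n,g_0)$, because $\dv\sigma_j=0$. They are therefore smooth, and so are $x$ and $g_j$.
\end{proof}

\section{Harmonic forms on finite coverings}\label{sec:coverings}

This section is devoted to the following sharper form of Theorem \ref{th:Kazhdan}.

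\begin{theorem}\label{th:Kazhdan2}
Assume that $n=3$, or that $M$ is arithmetic and $b_1(M)>0$. Then there are induced forms $\alpha_j$ on $M$ (see Definition \ref{def:induced}) such that $\Kcal_{\alpha_j}\to\Kcal_\tau$.
\end{theorem}

The next lemma spares us the computation of the limit.

\begin{lemma}\label{lem:invariant}
Let $\Kcal\ne0$ be a limit of Gram kernels of harmonic forms $\alpha_j$ on $M$. If $\Kcal$ is invariant under the diagonal action of $G$, then it is a positive multiple of $\Kcal_\tau$.
\end{lemma}

\begin{proof}
Let $x_j$ be a primitive of $\alpha_j$, and set $\psi(p,q)=\lim|x_j(p)-x_j(q)|^2$. This is a double integral of $\Kcal$, so it is $G$-invariant and depends only on the distance from $p$ to $q$. By invariance, $|\alpha_j|^2$ converges to a constant $nc$, and $c>0$ since $\Kcal\neq 0$. As $x_j$ is harmonic, we have $\Delta_q\psi=2nc$, and clearly $\psi(p,p)=0$. These two conditions determine a smooth radial function uniquely. The same reasoning applies to $\tau$ with $c=1$. Since $\Kcal=-\frac12d_pd_q\psi$, we get $\Kcal=c\Kcal_\tau$.
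\end{proof}

\subsection{The arithmetic case}
Let $\omega\ne0$ be a harmonic $1$-form on $M$ with integral periods. The commensurator of $\Gamma$ is dense in $G$, and each of its elements $a$ gives a finite orbit $O_a=\Gamma\backslash\Gamma a\Gamma$ of $\Gamma$ in $\Gamma\backslash G$. Hence there are infinitely many such orbits. Any sequence of distinct finite $\Gamma$-orbits in $\Gamma\backslash G$ equidistributes with respect to the Haar probability measure (Benoist and Quint \cite[Corollaire 1.2]{BQ}; for Hecke orbits see also Eskin and Oh \cite{EO}).

The form $a^*\omega$ has integral periods on $\Gamma_1\backslash\Hb^n$, where $\Gamma_1=\Gamma\cap a^{-1}\Gamma a$. The associated induced form with $c=|O_a|^{-1/2}$ has the Gram kernel
\[
	(X,Y)\longmapsto\frac1{|O_a|}\sum_{g\in O_a}\omega(g_*X)\,\omega(g_*Y).
\]
Along a sequence of distinct orbits this converges to $\int_{\Gamma\backslash G}\omega(g_*X)\omega(g_*Y)\,dg$, which is nonzero and $G$-invariant. After rescaling the forms, Lemma \ref{lem:invariant} proves Theorem \ref{th:Kazhdan2} in this case.

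\subsection{The three dimensional case}
Let $n=3$. We shall use three known results.
\begin{enumerate}[\rm (A)]
\item There are closed, connected, oriented, $\pi_1$-injective immersed minimal surfaces $S_j\to M$ whose principal curvatures tend to $0$ uniformly, and whose normalized area measures on the Grassmann bundle of oriented $2$-planes of $M$ converge to the Haar measure. This is due to Al Assal \cite[Theorem 1.1]{AlAssal}; the curvature estimate is Seppi's \cite{Seppi}.

\item Let $S\to M$ be a closed oriented minimal surface with shape operator $A$ and principal curvatures $\pm\lambda$, where $|\lambda|\le\kappa<1$. The normal exponential map identifies the covering $W$ of $M$ associated with $\Lambda=\pi_1(S)$ with $S\times\R$. The metric is $dt^2+|(\cosh t+A\sinh t)\,\cdot\,|^2$, and $t$ is the signed distance from $S$ (Uhlenbeck \cite{Uhlenbeck}).

\item Finitely generated subgroups of $\Gamma$ are separable (Agol \cite[Theorem 9.2]{Agol}). By Scott \cite[Lemma 1.4]{Scott}, if $\wh W\to M$ is a covering with finitely generated fundamental group, then every compact subset of $\wh W$ embeds in an intermediate finite covering of $M$.
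\end{enumerate}

Let $\chi\colon\R\to\R$ be a smooth odd function which equals $\frac12$ for large $t$, and set
\[
	e(\chi)^2=\int_\R\Big(\chi'(t)-\frac1{2\cosh^2t}\Big)^2\cosh^2t\,dt .
\]
By truncating $\frac12\tanh t$ we can make $e(\chi)$ arbitrarily small. The form $d\chi(t)$ is then nearly harmonic on $W$ if $\kappa$ is small. This does not imply that it is close to its harmonic representative on a finite covering, since there the flux through $S$ has to find a way back. We shall let it return through a second copy of $S$. We write $|S|$ for the area of $S$.

\begin{lemma}\label{lem:twocopies}
Let $S$ be as in {\rm (B)} with $\kappa\le\frac12$, and let $\chi$ be as above. For every sufficiently large $R$ there is a finite covering $M_1\to M$ containing two disjoint embedded lifts $C_1,C_2$ of the collar $C=\{|t|\le R\}\subset W$, with the following property. Let $\eta$ be the $1$-form on $M_1$ which equals $d\chi(t)$ on $C_1$, $-d\chi(t)$ on $C_2$, and $0$ elsewhere. Then $\eta$ is closed with integral periods, and its harmonic representative $\omega$ satisfies
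\begin{equation}\label{eq:close}
	\|\omega-\eta\|_{L^2(M_1)}\le c_M\big(e(\chi)+\kappa^2+e^{-R}\big)\,|S|^{1/2},
\end{equation}
where $c_M$ depends only on $M$.
\end{lemma}

\begin{proof}
The letter $c$ denotes constants depending only on $M$. Let $\wt C\subset\Hb^3$ be the preimage of $C$. We take $R$ so large that $\tanh R>\kappa$, that $\chi'(t)=0$ for $|t|\ge R-3$, and that every nontrivial element of $\Lambda$ moves every point of $\partial\wt C$ by at least $2$. By the first condition and (B), the set $\wt C$ is convex. Let $\varpi\colon\Hb^3\to\wt C$ be the nearest point projection; it is $1$-Lipschitz and descends to $W$.

\smallskip
\noindent{\em Step 1: Disjoint cones.}
For $y\in\partial\wt C$, let $V_y$ be the open convex cone with vertex $y$ and half-angle $\pi/4$ around the outer normal. Suppose that $z\in V_y$ and $y'=\varpi(z)\ne y$. By convexity, the triangle $yy'z$ has an angle $>\pi/4$ at $y$ and an angle $\ge\pi/2$ at $y'$. The formula for the angle of parallelism gives $\sinh\mathrm{dist}(y,y')<1$. Hence
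\begin{equation}\label{eq:cone}
	\mathrm{dist}(\varpi(z),y)<0.9\quad\text{for all }z\in V_y .
\end{equation}
Choose a maximal $2$-separated subset $\Sigma\subset\partial C$, for the distance of $W$. It is finite, and its preimage in $\Hb^3$ is $2$-separated. By \eqref{eq:cone}, the cones with vertices in this preimage are at mutual distances at least $0.2$. Thus the cones $V_y$, $y\in\Sigma$, embed disjointly in $W$. We identify each of them with one of its lifts.

\smallskip
\noindent{\em Step 2: The covering.}
The pairs of endpoints of axes of elements of $\Gamma$ are dense in $\Sph\times\Sph$. So there is $\gamma_y\in\Gamma$ whose axis has both endpoints in the interior of the ideal boundary of $V_y$. Pick a point $w_y$ on this axis and set
\[
	D_y^\pm=\{z\colon\mathrm{dist}(z,\gamma_y^{\pm1}w_y)<\mathrm{dist}(z,w_y)\}.
\]
After replacing $\gamma_y$ by a power, its translation length $l_y$ is at least $1$, and the half-spaces $D_y^\pm$ have closures inside the open cone $V_y$, also at infinity. The latter condition is stable under small changes of the vertex and the axis of the cone. Since $\Gamma$ acts cocompactly on the unit tangent bundle, we can make these choices so that $\mathrm{dist}(y,w_y)+l_y\le c$.

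The isometry $\gamma_y$ maps the complement of $D_y^-$ onto the closure of $D_y^+$. Take two copies of $W\setminus\bigcup_{y\in\Sigma}(D_y^+\cup D_y^-)$. For every $y\in\Sigma$, glue the plane $\partial D_y^-$ in each copy to the plane $\partial D_y^+$ in the other copy by $\gamma_y$. This gives a connected hyperbolic manifold $\wh W$ without boundary. It is complete, because the pieces are complete and the seams are at mutual distances at least $0.2$. Since $\gamma_y\in\Gamma$, the projections of the two pieces define a local isometry $\wh W\to M$, which is therefore a covering. The group $\pi_1(\wh W)$ is the free product of two copies of $\Lambda$ and a free group of finite rank. Let $C_1,C_2\subset\wh W$ be the two copies of $C$.

Let $z\in\partial C$, and let $z_1\in C_1$ and $z_2\in C_2$ be its copies. Choose $y\in\Sigma$ within distance $2$ of $z$. In the first piece, go along geodesic segments from $z_1$ to $y$, then to $w_y$, and then along the axis of $\gamma_y$ to $\partial D_y^+$. Continue in the second piece from $\partial D_y^-$ to $w_y$, to $y$, and to $z_2$. By convexity, these segments lie in $C\cup V_y$ and avoid $D_y^\pm$. We get a path from $z_1$ to $z_2$ of length at most $c$. Let $T_z\subset\wh W$ be its $r_0$-neighborhood, where $0<r_0<0.1$ is fixed and smaller than the injectivity radius of $M$.

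The set $T_z$ lies in the part $\{|t|\ge R-3\}$ of the two pieces. A geodesic of length $r_0$ crosses at most one seam, and by \eqref{eq:cone} a crossing changes the value of $\varpi$ by less than $1.8$. So $\varpi$ maps $T_z$ into the ball of radius $5$ around $z$ in $W$. The part of the convex surface $\partial\wt C$ inside a ball of radius $5$ has area at most $c$. Consequently,
\begin{equation}\label{eq:overlap}
	\mathrm{Area}\{z\in\partial C\colon p\in T_z\}\le c\quad\text{for every }p\in\wh W .
\end{equation}
By (C), the closure of $C_1\cup C_2\cup\bigcup_zT_z$ embeds in an intermediate finite covering $M_1$ of $M$.

\smallskip
\noindent{\em Step 3: The estimate.}
The form $\eta$ is the differential of the map $M_1\to\R/\Z$ which equals $\chi(t)$ on $C_1$, $-\chi(t)$ on $C_2$, and $\frac12$ elsewhere. So it has integral periods. Write $\omega=\eta-df$. Let $\tilde f$ be the function on $C$ given by $f|_{C_1}-f|_{C_2}$.

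On $T_z$ the form $df=-\omega$ is harmonic. The interior estimate bounds $|df|^2$ along our path by $c\int_{T_z}|df|^2$, and hence $|\tilde f(z)|^2\le c\int_{T_z}|df|^2$. By \eqref{eq:overlap} we get
\begin{equation}\label{eq:Poincare}
	\int_{\partial C}|\tilde f|^2\le c\,\|df\|_{L^2(M_1)}^2 .
\end{equation}

The volume form of $W$ is $J\,dS\,dt$, where $J=\cosh^2t-\lambda^2\sinh^2t$. Set $\zeta=dt/(2J)$. Since $(1-\kappa^2)\cosh^2t\le J\le\cosh^2t$, we have
\[
	\|d\chi(t)-\zeta\|_{L^2(W)}\le(e(\chi)+c\kappa^2)\,|S|^{1/2}.
\]
The area element of $\partial C$ is $J\,dS$, and there $J\ge e^{2R}/6$. So \eqref{eq:Poincare} gives
\[
	\Big|\int_C\la\zeta,d\tilde f\ra\Big|
	=\frac12\Big|\int_S\big(\tilde f(\cdot,R)-\tilde f(\cdot,-R)\big)\,dS\Big|
	\le c\,e^{-R}|S|^{1/2}\|df\|_{L^2(M_1)} .
\]
Inserting the last two estimates into
\[
	\|df\|_{L^2(M_1)}^2=\int_{M_1}\la\eta,df\ra=\int_C\la d\chi(t)-\zeta,d\tilde f\ra+\int_C\la\zeta,d\tilde f\ra
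\]
proves \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Kazhdan2} for $n=3$]
Fix $\chi$ with $e(\chi)\le 1$. Apply Lemma \ref{lem:twocopies} to the surfaces $S_j$ in (A), with $R=R_j\to\infty$. We obtain finite coverings $\Gamma_j\backslash\Hb^3$ and forms $\eta_j,\omega_j$ on them. Let $\alpha_j$ be the form induced by $\omega_j$ with $c=|S_j|^{-1/2}$. We have
\[
	|S_j|^{-1}\|\eta_j\|^2_{L^2}\to2\int_\R\chi'(t)^2\cosh^2t\,dt=1+O(e(\chi)).
\]
By \eqref{eq:close} the norms $\|\alpha_j\|_0$ are bounded, so a subsequence of $\Kcal_{\alpha_j}$ converges to a kernel $\Kcal^\chi$. The trace of $\Kcal^\chi$ on the diagonal has integral $1+O(e(\chi))$ over $M$.

We show that $\Kcal^\chi$ is nearly $G$-invariant. Let $\varphi$ be a smooth compactly supported $1$-form on $\Hb^3$. For a $1$-form $\xi$ on $\Gamma_j\backslash\Hb^3$ set
\[
	q_j(\xi)=\frac1{|S_j|}\sum_{\gamma\in\Gamma_j\backslash\Gamma}\Big(\int_{\Hb^3}\la\gamma^*\xi,\varphi\ra\Big)^2 .
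\]
Then $q_j(\omega_j)$ converges to the pairing $\Kcal^\chi[\varphi]$ of $\Kcal^\chi$ with $\varphi\otimes\varphi$. Moreover, $\sqrt{q_j}$ is a seminorm, and $q_j(\xi)\le C_\varphi|S_j|^{-1}\|\xi\|^2_{L^2}$ by the Cauchy--Schwarz inequality.

For an oriented surface $\wt S\subset\Hb^3$ which is either a lift of $S_j$ or a totally geodesic plane, let $t_{\wt S}$ be its signed distance function and set
\[
	F(\wt S)=\Big(\int_{\Hb^3}\chi(t_{\wt S})\,d^*\varphi\Big)^2 .
\]
This vanishes unless $\wt S$ meets a fixed ball. The lifts to $\Hb^3$ of the two embedded collars are pairwise disjoint, and $R_j\to\infty$. So for large $j$ at most one of them contributes to each integral $\int\la\gamma^*\eta_j,\varphi\ra$. Fixing a lift $\wt S_j$ of $S_j$ with group $\Lambda_j\cong\pi_1(S_j)$, we get
\[
	q_j(\eta_j)=\frac2{|S_j|}\sum_{\gamma\in\Gamma/\Lambda_j}F(\gamma\wt S_j).
\]

On the space of oriented planes $\Delta\subset\Hb^3$, the function $F$ is continuous with compact support. Hence there is a continuous compactly supported function $w$ on the Grassmann bundle of $\Hb^3$ such that $F(\Delta)=\int_\Delta w$ for every $\Delta$, where $w$ is evaluated on the tangent planes. Since the principal curvatures of $S_j$ tend to $0$, the lifts which meet a fixed ball become uniformly $\Cscr^1$-close to planes on compact sets, and their distance functions become uniformly close to those of the planes. Thus $F(\gamma\wt S_j)=\int_{\gamma\wt S_j}w+o(1)$, uniformly in $\gamma$. Only $O(|S_j|)$ lifts meet the fixed ball, because each of them has area at least $1$ in a slightly larger ball. Now (A) gives
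\[
	\lim_{j\to\infty}q_j(\eta_j)=I_\chi(\varphi):=2\int F(\Delta)\,d\Delta,
\]
where $d\Delta$ is a $G$-invariant measure on the space of planes. In particular, $I_\chi(g^*\varphi)=I_\chi(\varphi)$ for all $g\in G$. By \eqref{eq:close} we conclude that
\begin{equation}\label{eq:almost}
	\big|\Kcal^\chi[\varphi]^{1/2}-I_\chi(\varphi)^{1/2}\big|\le C'_\varphi\,e(\chi),
\end{equation}
with a constant independent of $\chi$.

Finally let $e(\chi)\to0$. A subsequence of the kernels $\Kcal^\chi$ converges to a kernel $\Kcal$, which is again a limit of Gram kernels of induced forms. It is nonzero, since its trace has integral $1$. By \eqref{eq:almost}, applied to $\varphi$ and to $g^*\varphi$, it is $G$-invariant. Lemma \ref{lem:invariant} and a rescaling complete the proof.
\end{proof}

\section{Construction of minimal immersions into tori}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:Kazhdan}]
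After passing to a finite covering, we may assume that $M$ is oriented and, in case (ii), that $b_1(M)>0$. Theorem \ref{th:Kazhdan2} provides induced forms
\[
	\alpha_j=\sqrt{c_j}\,(\gamma^*\omega_j)_{\gamma\in\Gamma_j\backslash\Gamma}
\]
with $\Kcal_{\alpha_j}\to\Kcal_\tau$. Let $N_j$ be the index of $\Gamma_j$, let $\Gamma_j'$ be the intersection of its conjugates in $\Gamma$, and set $M_j=\Gamma_j'\backslash\Hb^n$. Each $\gamma^*\omega_j$ is a harmonic form with integral periods on $M_j$. Integration gives a harmonic map $u_j\colon M_j\to\R^{N_j}/\Z^{N_j}$ such that $c_ju_j^*g_{\rm flat}$ is the lift of $\alpha_j\cdot\alpha_j$. These tensors converge smoothly on $M$ to $\tau\cdot\tau=g_0$, which proves Theorem \ref{th:Kazhdan}.

Let $g_j$ and $\tilde\alpha_j$ be given by Theorem \ref{th:correction}. The components of $\tilde\alpha_j-\alpha_j$ are exact on $M_j$, so the components of $\tilde\alpha_j/\sqrt{c_j}$ still have integral periods. They define a map $\tilde u_j\colon M_j\to\R^{N_j}/\Z^{N_j}$ which is harmonic for the lift of $g_j$ and satisfies $c_j\tilde u_j^*g_{\rm flat}=g_j$. Hence $\tilde u_j$ is a minimal immersion. Since $g_j\to g_0$ in $\Cscr^r(M)$, Theorem \ref{th:main} holds with $M'=M_j$ and $u=\tilde u_j$ for any large $j$.
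\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Choose a closed arithmetic hyperbolic $n$-manifold with positive first Betti number \cite{Millson}. Apply Theorem \ref{th:main} with $r=2$ and a sufficiently small error, and multiply the flat metric by $c$. This gives the required submanifold of a torus. Its lift to $\R^N$ is defined on the covering of $M'$ associated with the kernel of $u_*\colon\pi_1(M')\to\Z^N$. The lift is complete and has the same curvatures. It is proper, because it is equivariant with respect to a discrete group of translations which acts cocompactly on its domain.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning). Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{AlAssal} F. Al Assal, Limits of asymptotically Fuchsian surfaces in a closed hyperbolic 3-manifold. arXiv:2309.02164.

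\bibitem{ALRT} M. Ancona, F. Labourie, A. Roig Sanchis and J. Toulisse, Minimal surfaces with negative curvature in large dimensional spheres. Preprint (2025).

\bibitem{Beckner} W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality. Ann. of Math. (2) {\bf 138} (1993), 213--242.

\bibitem{BQ} Y. Benoist and J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. Ann. of Math. (2) {\bf 174} (2011), 1111--1162.

\bibitem{BE} M. Berger and D. Ebin, Some decompositions of the space of symmetric tensors on a Riemannian manifold. J. Differential Geom. {\bf 3} (1969), 379--392.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. Geom. Funct. Anal. {\bf 5} (1995), 731--799.

\bibitem{Bryant} R. L. Bryant, Minimal surfaces of constant curvature in $S^n$. Trans. Amer. Math. Soc. {\bf 290} (1985), 259--271.

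\bibitem{Caniato} R. Caniato, Negatively curved minimal surfaces in the round four-sphere. arXiv:2610.12238.

\bibitem{CH} J. Choe and J. Hoppe, Higher dimensional Schwarz's surfaces and Scherk's surfaces. Calc. Var. Partial Differential Equations {\bf 57} (2018).

\bibitem{DS} A. J. Di Scala, Minimal immersions of K\"ahler manifolds into Euclidean spaces. Bull. London Math. Soc. {\bf 35} (2003), 825--827.

\bibitem{EO} A. Eskin and H. Oh, Ergodic theoretic proof of equidistribution of Hecke points. Ergodic Theory Dynam. Systems {\bf 26} (2006), 163--167.

\bibitem{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor and G. Patchell, A new source of purely finite matricial fields. arXiv:2603.24502.

\bibitem{KM} J. Kahn and V. Markovi\'c, Immersing almost geodesic surfaces in a closed hyperbolic three manifold. Ann. of Math. (2) {\bf 175} (2012), 1127--1190.

\bibitem{KlM} D. Y. Kleinbock and G. A. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces. Amer. Math. Soc. Transl. Ser. 2 {\bf 171} (1996), 141--172.

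\bibitem{Labourie} F. Labourie, Asymptotic counting of minimal surfaces and of surface groups in hyperbolic 3-manifolds. S\'eminaire Bourbaki, Exp. 1179 (2021).

\bibitem{McMullen} C. T. McMullen, Entropy on Riemann surfaces and the Jacobians of finite covers. Comment. Math. Helv. {\bf 88} (2013), 953--964.

\bibitem{Meeks} W. H. Meeks III, The theory of triply periodic minimal surfaces. Indiana Univ. Math. J. {\bf 39} (1990), 877--936.

\bibitem{Millson} J. J. Millson, On the first Betti number of a constant negatively curved manifold. Ann. of Math. (2) {\bf 104} (1976), 235--247.

\bibitem{NS} T. Nagano and B. Smyth, Minimal varieties and harmonic maps in tori. Comment. Math. Helv. {\bf 50} (1975), 249--265.

\bibitem{Scott} P. Scott, Subgroups of surface groups are almost geometric. J. London Math. Soc. (2) {\bf 17} (1978), 555--565.

\bibitem{Seppi} A. Seppi, Minimal discs in hyperbolic space bounded by a quasicircle at infinity. Comment. Math. Helv. {\bf 91} (2016), 807--839.

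\bibitem{Song} A. Song, Random harmonic maps into spheres. arXiv:2402.10287.

\bibitem{Uhlenbeck} K. K. Uhlenbeck, Closed minimal surfaces in hyperbolic 3-manifolds. In: Seminar on minimal submanifolds, Ann. of Math. Stud. {\bf 103}, Princeton Univ. Press (1983), 147--168.

\bibitem{Wente} H. C. Wente, An existence theorem for surfaces of constant mean curvature. J. Math. Anal. Appl. {\bf 26} (1969), 318--344.

\bibitem{Yau} S.-T. Yau, Problem section. In: Seminar on differential geometry, Ann. of Math. Stud. {\bf 102}, Princeton Univ. Press (1982), 669--706.

\end{thebibliography}

\end{document}
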